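# Wood's nonabelian Cohen–Lenstra conjecture for 2-groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wood's conjecture on the average number of unramified $G$-extensions of quadratic fields for every finite 2-group $G$, with the predicted exponent of $\log X$. In particular, every finite 2-group is the Galois group of an unramified extension of a quadratic field. We also determine the exponent for all higher moments, which disproves a conjecture of Klys, and we realize every finite $p$-group with prescribed inertia groups. All results are unconditional.

## 1. Introduction

### 1.1. The problem and earlier work

The Galois closure over $\mathbb Q$ of an unramified $G$-extension of a quadratic field has Galois group $G'\subset G\wr S_2$. Let $\pi:G'\to S_2=\langle\sigma\rangle$ be the projection. Let $C$ be the set of involutions outside $\ker\pi$, and let $b$ be the number of conjugacy classes in $C$. The group $G'$ is always *admissible*: it contains $(1,\sigma)$, it is generated by $C$, and $\ker\pi$ projects onto the first factor $G$.

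Bhargava asked for the average number $E^\pm(G,G')$ of such extensions over real or imaginary quadratic fields. Wood [W, Conjecture 1.1] conjectured a finite value when $b=1$, and $E^\pm(G,G')=\infty$ when $b>1$. In the second case she predicted that the average over discriminants up to $X$ grows like $(\log X)^{b-1}$. Every nontrivial 2-group falls in the second case. For 2-groups, Klys [Kl] conjectured further that the $r$-th moment grows like $(\log X)^{b^r-1}$.

The best earlier results for 2-groups that I know of are the following.

* Wood [W] treated elementary abelian $G$. Other abelian $G$ are governed by the theorems of Fouvry–Klüners [FK] and Smith [Sm] on 2-class groups.
* Alberts [A2] treated the two nonabelian groups of order 8, with $|G'|=16$. Alberts–Klys [AK] computed higher moments in the quaternion case.
* Klys [Kl] computed all moments when $G'$ is a central extension of $\mathbb F_2^n$ by $\mathbb F_2$.

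For a general 2-group $G$, it was not known that even one quadratic field has an unramified $G$-extension. This is conjectured for all finite groups [KNS, Kö]. For solvable $G$, Kim obtained base fields of degree at most $\exp(G)$; see [Kö].

Let $\mathrm{ge}(G)$ be the least $e$ such that $G$ is generated by elements of order dividing $e$. König [Kö] lowered Kim's bound to $\mathrm{ge}(G)$ for $p$-groups of class at most $p$ and for certain products and wreath products. König–Neftin–Sonn [KNS] asked whether every $G$ has a tame realization over $\mathbb Q$ with all ramification indices dividing $\mathrm{ge}(G)$. Results on the Grunwald problem, such as [D], control only finitely many places and do not decide these questions.

### 1.2. Results

Let $G'$ be a finite 2-group with a surjection $\pi:G'\to S_2$. Suppose that the set $C$ of involutions outside $\ker\pi$ generates $G'$. For a fundamental discriminant $d$, let $\nu(d)$ be the number of surjections $\varphi:G_{\mathbb Q}\to G'$ such that $\pi\varphi$ cuts out $\mathbb Q(\sqrt d)$ and the field cut out by $\varphi$ is unramified over $\mathbb Q(\sqrt d)$ at all places.

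Consider the subgroups $H\subset(G')^r$ that are generated by $H\cap C^r$ and project onto every factor. Let $b_r$ be the largest number of $H$-conjugacy classes in $H\cap C^r$ among these subgroups. Thus $b_1=b$.

**Theorem A.** *For every $r\ge1$ and either sign,*
$$\sum_{0<\pm d\le X}\nu(d)^r=X(\log X)^{b_r-1+o(1)}.$$
*For $r=1$ and $d<0$, the same holds if the image in $C$ of a fixed complex conjugation is prescribed.*

**Corollary B.**

1. *Wood's conjecture holds for every finite 2-group $G$ and every admissible $G'$. The average up to $X$ is $(\log X)^{b-1+o(1)}$.*
2. *For every finite 2-group $G$ and either sign, there are $\gg X/\log X$ fields $\mathbb Q(\sqrt d)$ with $0<\pm d\le X$ that have an unramified $G$-extension.*
3. *Klys's conjecture is false: there is a group $G'$ of order 64 with $b=6$ and $b_2\ge48$.*

These follow from a counting theorem over any number field.

**Theorem C.** *Let $K$ be a number field and $S$ a finite set of places containing those above $2\infty$. Let $G\ne1$ be a finite 2-group generated by a union $C$ of $b$ conjugacy classes of involutions. Consider the surjections $\varphi:G_K\to G$ such that*

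* *every nontrivial inertia group outside $S$ is generated by an element of $C$, and*
* *the product of the norms of the ramified primes outside $S$ is at most $X$.*

*Their number is $X(\log X)^{b-1+o(1)}$.*

*The same holds if we fix $c_0\in C$ and $\chi_0:G_K\to\mathbb Z/2$ unramified outside $S$, and require $\varphi=c_0^{\chi_0}$ on a chosen decomposition group at each place of $S$.*

Existence alone has a short proof that works for all primes.

**Theorem D.** *Let $K$ be a number field, $S$ a finite set of places, and $G=\langle g_1,\dots,g_r\rangle$ a finite $p$-group. There is a tame $G$-extension of $K$, split at $S$, in which every nontrivial inertia group is conjugate to some $\langle g_i\rangle$.*

*Consequently the question of König–Neftin–Sonn has a positive answer for all nilpotent groups. Moreover, every finite nilpotent group $G$ is the Galois group of an unramified extension of a cyclic number field of degree $\prod_{p\mid |G|}p$.*

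We do not obtain asymptotic formulas with a leading constant, and we prove nothing about Wood's conjecture for groups that are not 2-groups. The $o(1)$ terms are ineffective.

### 1.3. Method

As in Alberts [A1], the lifts of a Galois homomorphism through an abelian kernel form a torsor under cocycles. Wiles's formula counts these cocycles by local data, up to a finite dual Selmer group that does not grow with the ramification.

We iterate this along a central series. An extension then becomes a colouring of primes by elements of $G$, subject to one condition at each coloured prime and a *bounded* number of global conditions (§2). This description is related to Koch's presentation [Ko] and to the parametrization of Koymans–Pagano [KP].

We show that the local conditions are independent once boundedly many are omitted (§4). A reciprocity law converts the omitted ones into boundedly many further global conditions (§5). The Chevalley–Warning theorem and a second moment estimate then show that all the global conditions cost only a constant factor (§6).

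Several ideas are borrowed. Differencing over grids of primes comes from Smith [Sm]; we carry it out with Gowers's box norms [G] and Host–Kra cubes [HK]. The reciprocity law is a form of the cyclic symmetry of Milnor invariants (see [Mo]). Using Chevalley–Warning to kill obstructions goes back to Shafarevich [NSW, §9.6]. The design in §6 is modelled on local decoding of Reed–Muller codes.

**Notation.** Homomorphisms are continuous. We write $|\mathfrak a|$ for the norm of an ideal, $\omega(\mathfrak a)$ for its number of prime factors, and $\gamma_j$ for the lower central series. Iterated commutators are left-normed.

## 2. Extensions as colourings

Fix a prime $p$ and a finite set $S$ of places of $K$ containing those above $p\infty$. The dual Selmer group
$$V_S=\{a\in K^\times/K^{\times p}:\ a\in K_v^{\times p}\text{ for }v\in S,\quad p\mid v(a)\text{ for }v\notin S\}$$
is finite. By Chebotarev's theorem it vanishes after enlarging $S$. It suffices to prove Theorems C and D for a larger $S$, so we assume $V_S=0$. By Poitou–Tate duality, $H^2(K,\mathbb F_p)$ then injects into $\prod_vH^2(K_v,\mathbb F_p)$.

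A prime $q\notin S$ can ramify in a $p$-extension only if $|q|\equiv1\pmod p$. For each such $q$, choose a Frobenius lift $\sigma_q$ and an inertia element $\tau_q$ in a decomposition group, so that its maximal pro-$p$ quotient is
$$\langle\sigma_q,\tau_q\mid\sigma_q\tau_q\sigma_q^{-1}=\tau_q^{|q|}\rangle.$$
For a finite set $R$ of such primes, let $\Gamma_R$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S\cup R$.

For local conditions $\mathcal L=(L_v)$ that are unramified almost everywhere, Wiles's formula (see [A1]) reads
$$\frac{|H^1_{\mathcal L}(K,\mathbb F_p)|}{|H^1_{\mathcal L^*}(K,\mu_p)|}=\frac{p}{|\mu_p(K)|}\prod_v\frac{|L_v|}{p}.$$
Take no condition at $S\cup R$ and the unramified condition elsewhere. The dual Selmer group lies in $V_S=0$, so each prime of $R$ multiplies $|\mathrm{Hom}(\Gamma_R,\mathbb F_p)|$ by $p$.

Fix $a_1,\dots,a_h\in G_K$ whose images minimally generate $\Gamma_\varnothing$. Evaluation at the $a_i$ and the $\tau_q$ is injective. By the count just made, it is an isomorphism
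$$\mathrm{Hom}(\Gamma_R,\mathbb F_p)\cong\mathbb F_p^h\times\mathbb F_p^R.\tag{2.1}$$

Fix a finite set $\mathcal P$ of such primes and put $\Gamma=\Gamma_{\mathcal P}$. Let $F$ be the free pro-$p$ group on $e_1,\dots,e_h$ and $x_q$ for $q\in\mathcal P$. By (2.1), the map
$$\theta:F\to\Gamma,\qquad e_i\mapsto a_i,\quad x_q\mapsto\tau_q,$$
is surjective. Choose $y_q\in\theta^{-1}(\sigma_q)$.

For each $v\in S$, fix a decomposition group and finitely many generators of its maximal pro-$p$ quotient. Let $W$ be a family consisting of one lift to $F$ of each of these generators. The size of $W$ does not depend on $\mathcal P$. We call these choices a *presentation*.

**Lemma 2.1.** *Let $G$ be a finite $p$-group and $\psi:F\to G$ a homomorphism. If $\psi$ factors through $\theta$, then*
$$\psi(y_q)\psi(x_q)\psi(y_q)^{-1}=\psi(x_q)^{|q|}\qquad(q\in\mathcal P).\tag{2.2}$$
*Conversely, suppose that (2.2) holds and that $\psi$ agrees on $W$ with $\varphi_0\theta$ for some $\varphi_0:\Gamma\to G$. Then $\psi=\varphi\theta$ for a homomorphism $\varphi:\Gamma\to G$ that equals $\varphi_0$ on the chosen decomposition groups at $S$.*

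*Proof.* The first assertion is clear. For the converse, induct on $|G|$. Take a central subgroup $Z$ of order $p$, and write $\psi\bmod Z=\bar\varphi\theta$.

The map $\bar\varphi$ lifts to $G$ at every place. At $S$ use $\varphi_0$, at $\mathcal P$ use (2.2), and elsewhere $\bar\varphi$ is unramified. Hence it has a global lift $\varphi_1:G_K\to G$, and all lifts are the twists $f\varphi_1$ with $f\in\mathrm{Hom}(G_K,Z)$.

Apply (2.1) to a set $R$ containing $\mathcal P$ and the primes outside $S$ ramified in $\varphi_1$. We obtain a twist $\varphi$ unramified outside $S\cup\mathcal P$, with $\varphi(a_i)=\psi(e_i)$ and $\varphi(\tau_q)=\psi(x_q)$. Then $\varphi\theta=\psi$. ∎

*Proof of Theorem D.* Let $\mathcal P$ be a large ordered set of primes outside $S$ with $|q|\equiv1\pmod{p|G|}$. For $y\in F$, let $\mu(q_1,\dots,q_l;y)\in\mathbb F_p$ be the coefficient of $(x_{q_1}-1)\cdots(x_{q_l}-1)$ in the Magnus expansion of $y$. The $|G|$-th power of the augmentation ideal of $\mathbb F_p[G]$ vanishes. So if $\psi:F\to G$ kills the $e_i$, then
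$$\psi(y)=1+\sum_{1\le l\le|G|}\ \sum_{q_1,\dots,q_l}\mu(q_1,\dots,q_l;y)\,(\psi(x_{q_1})-1)\cdots(\psi(x_{q_l})-1).$$

Let $m>|G|$ be a power of $p$. By Ramsey's theorem, a large enough $\mathcal P$ has a subset of size $rm$ on which, for $l\le|G|$:

* $\mu(q_1,\dots,q_l;w)$ depends only on $w\in W$ and the order type of $(q_1,\dots,q_l)$;
* $\mu(q_1,\dots,q_l;y_q)$ depends only on the order type of $(q,q_1,\dots,q_l)$.

Here order types record equalities as well. Cut this subset into $r$ consecutive intervals of length $m$. Put $\psi(x_q)=g_i$ on the $i$-th interval, and send all other generators to 1.

Let $q$ lie in the $i$-th interval. Group the terms of $\psi(y_q)$ by their order type and by the intervals containing $q_1,\dots,q_l$. The terms in a group are equal. If they use $t\ge1$ distinct primes from some other interval, their number is divisible by $\binom mt$, and hence by $p$.

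So $\psi(y_q)\in\mathbb F_p[\langle g_i\rangle]$, and (2.2) holds. The same argument gives $\psi(W)=1$. Lemma 2.1 with $\varphi_0=1$ gives the extension.

For nilpotent $G$, apply this to each Sylow subgroup, with disjoint sets of ramified primes. This gives a tame realization with ramification indices dividing $\mathrm{ge}(G)$.

For the last assertion, first let $G$ be a $p$-group. Take the subgroup of $G\wr C_p$ generated by all conjugates of a generator of $C_p$, and realize it with these inertia generators, split at infinity. The kernel of its map to $C_p$ meets every inertia group trivially. This kernel contains $(g,g^{-1},1,\dots,1)$ for all $g$, so it surjects onto $G$. For nilpotent $G$, take the compositum over the Sylow subgroups. ∎

## 3. Random primes and random presentations

From now on $p=2$. Fix $0<\varepsilon<1/2$, let $X$ be large, and put
$$L=\log X,\qquad z=\exp(L^\varepsilon),\qquad\mathcal P=\{q\notin S:|q|\le2X\}.$$
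A quantity is *negligible* if it is $O(L^{-A})$ for every fixed $A$. Implied constants may depend on $K$, $S$, $\varepsilon$ and the finite groups involved.

A *cell* is the set of primes with norm in an interval
$$\big(z(1+1/L)^a,\ z(1+1/L)^{a+1}\big]\subset(z,2X],\qquad a\in\mathbb Z_{\ge0}.$$
By the prime ideal theorem, a cell with lower endpoint $Y$ has $\gg Y/L^2$ elements.

A *box* is a product of $k=O(\log L)$ cells. Thus $O(1)^k=L^{O(1)}$. A uniformly random tuple $\mathbf q$ in a box has distinct entries except with negligible probability.

We also choose the presentation at random. Conjugate the pairs $(\sigma_q,\tau_q)$ by independent Haar-random elements of $G_K$. Given the resulting $\theta$, choose the $y_q$ and the members of $W$ independently and uniformly in their fibres. Unless a variable is indicated, $\mathbb P$ and $\mathbb E$ refer to both the tuple and the presentation.

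The letter $\mathfrak s$ denotes a squarefree product of primes of $\mathcal P$ of norm at most $z$, with $|\mathfrak s|\le X$.

**Lemma 3.1.** *Fix $n_0$. There are numbers $\delta(\mathfrak s)\in(0,1]$ with the following properties.*

*(a) For fixed $B\ge1$ and $0<\vartheta\le1$, the sum $\sum_{\mathfrak s}B^{\omega(\mathfrak s)}\delta(\mathfrak s)^\vartheta/|\mathfrak s|$ is negligible. In particular $\delta(1)$ is negligible.*

*(b) Let $\mathbf q$ be random in a box, and let $q_0$ be an independent random element of a cell. Suppose that $\mathbf q$ determines, independently of the presentation:*

* *a surjection $\iota:F\to U$ with $|U|\le n_0$, which kills $x_q$ unless $q\mid\mathfrak s$ or $q$ occurs in $\mathbf q$;*
* *a function $\Psi:U\to\mathbb C$ with $|\Psi|\le1$, which has mean zero whenever $\mathbf q$ has distinct entries.*

*Then $\mathbb E\,\big|\mathbb E_{q_0}\Psi(\iota(y_{q_0}))\big|\ll\delta(\mathfrak s)$.*

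*Proof.* Consider nontrivial Galois extensions $E/K$ of degree at most $n_0$, with absolute discriminant $\Delta_E$. For a faithful irreducible character $\chi$ of $\mathrm{Gal}(E/K)$, put $T_\chi(Y)=\sum_{|q|\le Y}\chi(\mathrm{Frob}_q)$, omitting ramified primes. We use two known results, each for any fixed $0<a<1$ and a suitable $c>0$.

* Lemke Oliver–Smith [LS, Theorem 1.9]: for all but $O(\Delta^{2a})$ of the fields with $\Delta_E\le\Delta$, we have $|T_\chi(Y)|\le Ye^{-c\sqrt{\log Y}}$ for all such $\chi$ and all $Y\ge(\log\Delta_E)^{2+n_0/(2a)}$.
* Lagarias–Odlyzko [LO]: $T_\chi(Y)\ll Y^\beta+Ye^{-c\sqrt{\log Y}}$ when $\log Y\ge10[E:\mathbb Q](\log\Delta_E)^2$, where $\beta$ is the possible exceptional zero of $\zeta_E$. By the theorems of Stark [St] and Siegel, $1-\beta\gg\Delta_E^{-a}$.

Put $\eta=\exp(-L^{\varepsilon/3})$. Call $E$ *exceptional* if $\log\Delta_E\le L^2$ and $|T_\chi(Y)|>\eta Y$ for some such $\chi$ and some $Y\ge z$. By the first result, $O(\Delta^{2a})$ exceptional fields have $\Delta_E\le\Delta$. By the second, for any fixed $A$ and large $X$, none has $\Delta_E\le L^A$.

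Let $\mathfrak f_E$ be the product of the primes outside $S$ ramified in $E$. Since $\Delta_E\ll|\mathfrak f_E|^{n_0}$, the sum of $|\mathfrak f_E|^{-1/2}$ over exceptional $E$ is negligible. Write $\mathfrak f_E=\mathfrak f'_E\mathfrak f''_E$, where $\mathfrak f'_E$ collects the primes of norm at most $z$. Define
$$\delta(\mathfrak s)=\min\Big(1,\ \eta^{1/2}+\sum_{E\text{ exceptional},\ \mathfrak f'_E\mid\mathfrak s}|\mathfrak f''_E|^{-1/2}\Big).$$
We have $\sum_{\mathfrak s}B^{\omega(\mathfrak s)}/|\mathfrak s|\le L^{O(1)}$ and $B^{\omega(\mathfrak f')}/|\mathfrak f'|\ll|\mathfrak f'|^{-1/2}$. This gives (a) for $\vartheta=1$, and Hölder's inequality gives the other cases.

For (b), let $R$ be the set of primes that divide $\mathfrak s$ or occur in $\mathbf q$. The probability that all primes of $\mathfrak f''_E$ occur in $\mathbf q$ is at most
$$\prod_{q\mid\mathfrak f''_E}O(kL^2/|q|)\le|\mathfrak f''_E|^{-1/2}.$$
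So outside an event of probability $O(\delta(\mathfrak s))$, the tuple has distinct entries and no exceptional field is unramified outside $S\cup R$. Fix such a tuple. Every field of degree at most $n_0$ unramified outside $S\cup R$ has $\log\Delta_E\ll L\log L$, so it satisfies $|T_\chi(Y)|\le\eta Y$ for $Y\ge z$.

Let $F_R$ be the quotient of $F$ that kills the $x_q$ with $q\notin R$. The induced surjection $\theta_R:F_R\to\Gamma_R$ depends only on $(\tau_q)_{q\in R}$, and its kernel is the image of $\ker\theta$. Condition on $(\tau_q)_{q\in R}$. The images in $F_R$ of the $y_q$ with $q\notin R$ are then independent. Each is a uniform lift of a uniform conjugate of $\mathrm{Frob}_q$.

The conditional mean of $\Psi(\iota(y_q))$ is therefore $\bar\Psi(\mathrm{Frob}_q)$, where $\bar\Psi$ is a bounded class function of mean zero on the quotient $U/\iota(\ker\theta)$ of $\Gamma_R$. Expand $\bar\Psi$ in nontrivial irreducible characters. Each is faithful on the Galois group of some subextension, so the average of $\bar\Psi(\mathrm{Frob}_{q_0})$ over the cell is $O(L^2\eta)$.

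By independence, the average of $\Psi(\iota(y_{q_0}))$ differs from its conditional mean by $O(Lz^{-1/2})$ in expectation. This bound also absorbs the terms with $q_0\in R$. Both errors are $O(\eta^{1/2})$. ∎

We take $n_0$ large enough for the finitely many groups used below.

## 4. Independence and the upper bound

### 4.1. Box norms and cubes

Let $f$ be a function of independent variables $q_0,\dots,q_j$, with $j\ge1$. Take two independent copies $q_l^0,q_l^1$ of each variable. The box norm of $f$ is defined by
$$\|f\|^{2^{j+1}}=\mathbb E_{q_l^0,q_l^1}\prod_{\alpha\in\{0,1\}^{j+1}}\mathcal C^{|\alpha|}f(q_0^{\alpha_0},\dots,q_j^{\alpha_j}),$$
where $\mathcal C$ is complex conjugation. Equivalently,
$$\|f\|^{2^{j+1}}=\mathbb E_{q_l^0,q_l^1\ (l\ge1)}\Big|\mathbb E_{q_0}\prod_{\alpha\in\{0,1\}^j}\mathcal C^{|\alpha|}f(q_0,q_1^{\alpha_1},\dots,q_j^{\alpha_j})\Big|^2.\tag{4.1}$$

A *cylinder function* is a function that is independent of at least one of the variables. Repeated Cauchy–Schwarz gives the standard inequality
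$$|\mathbb E_{q_0,\dots,q_j}\,fg|\le\|f\|\tag{4.2}$$
whenever $g$ is a product of cylinder functions bounded by 1.

We say that $g$ has *lower order* if $|g|\le1$ and $g$ is determined by the values of $O(\log L)$ cylinder functions, each taking $O(1)$ values. Splitting into their joint level sets gives $|\mathbb E_{q_0,\dots,q_j}fg|\le L^{O(1)}\|f\|$ for such $g$.

Now let $N$ be a normal subgroup of a finite group $G$. Put $N_0=G$ and $N_i=\gamma_i(N)$ for $i\ge1$. Let $I$ be a finite set. For $A\subset I$ and $n\in N_{|A|}$, let $n^{[A]}$ be the function on subsets $B\subset I$ that equals $n$ if $A\subset B$ and 1 otherwise. A *cube* on $I$ is an element of the group generated by these functions.

If $\psi_B:F\to G$ are homomorphisms and $B\mapsto\psi_B(y)$ is a cube for each generator $y$ of $F$, then it is a cube for every $y\in F$.

**Lemma 4.1.** *(a) Two cubes that agree on all proper subsets of $I$ agree on $I$ modulo $N_{|I|}$.*

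*(b) Let $I=J\sqcup\{*\}$ with $|J|=j\ge1$, and let $\chi$ be a character of $N_j/N_{j+1}$. Suppose that $f:G\to\mathbb C$ satisfies $|f|=1$ and $f(ny)=\chi(n)f(y)$ for $n\in N_j$. For a cube $\mathbf h$, the ratio $f(\mathbf h(I))/f(\mathbf h(J))$ is determined by the values $\mathbf h(B)$ with $J\not\subset B$.*

*Proof.* The subgroups $U_A=\{n^{[A]}:n\in N_{|A|}\}$ satisfy $[U_A,U_B]\subset U_{A\cup B}$. List the subsets by increasing size. By descending induction, the product of each terminal segment of the $U_A$ is a normal subgroup of the cube group. So every cube is an ordered product $\prod_An_A^{[A]}$. If it is trivial on all proper subsets, evaluating at them in order gives $n_A=1$ for $A\ne I$. This proves (a).

For (b), take two cubes that agree whenever $J\not\subset B$. By (a) applied on $J$, they differ at $J$ by a left factor $n\in N_j$. Multiply one of them by $n^{[J]}$ to remove this difference. This does not change its ratio. The two cubes now agree on all proper subsets of $I$, and (a) applies. ∎

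### 4.2. Independence

Let $G$ be a finite 2-group. Fix a homomorphism $\psi_\varnothing:F\to G$, independent of the presentation, that kills $x_q$ for all $q\nmid\mathfrak s$. Give each coordinate $i$ of a box a *colour* $g_i\in G$.

For a tuple $\mathbf q$, let $\psi_{\mathbf q}:F\to G$ agree with $\psi_\varnothing$ on the $e_i$ and on the $x_q$ with $|q|\le z$. For $|q|>z$, put
$$\psi_{\mathbf q}(x_q)=\prod_{i:\,q_i=q}g_i,$$
with the product taken in a fixed order of the coordinates. To *switch off* a coordinate is to replace its colour by 1.

**Proposition 4.2.** *Suppose that the colours and the image of $\psi_\varnothing$ generate $G$. Let $D\ge1$ be at least the class of $G$. Let $\Theta$ be a set of coordinates such that each colour occurring in $\Theta$ occurs at least $D$ times outside $\Theta$. Then for any subsets $H_i\subset G$,*
$$\mathbb P\big(\psi_{\mathbf q}(y_{q_i})\in H_i\text{ for all }i\in\Theta\big)=\prod_{i\in\Theta}\frac{|H_i|}{|G|}+O\big(L^{O(1)}\delta(\mathfrak s)^\vartheta\big),\qquad\vartheta=2^{-D-1}.$$

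*Proof.* Let $N$ be the normal closure of the colours occurring in $\Theta$. Decompose the functions on $G/N_{j+1}$ under left translation by $N_j/N_{j+1}$, for each $j\ge1$. This shows that the functions on $G$ are spanned by the constant 1 and the following functions of mean zero:

* in *degree 0*, functions on $G/N$ of mean zero, bounded by 1;
* in *degree $j\ge1$*, functions $f$ as in Lemma 4.1(b) with $\chi\ne1$.

Expand each $1_{H_i}$ in a fixed basis of this kind. The constants give the main term. There are $L^{O(1)}$ other terms, each of the form $\mathbb E\prod_{i\in\Theta}f_i(\psi_{\mathbf q}(y_{q_i}))$. In such a term, let $j$ be the largest degree of a nonconstant $f_i$. Give the name 0 to a coordinate where it is attained.

Suppose $j=0$. The map $\iota=\psi_{\mathbf q}\bmod N$ does not depend on $q_0$, so only the factor $f_0$ varies with $q_0$. Lemma 3.1(b) bounds the term by $O(\delta(\mathfrak s))$.

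Suppose $j\ge1$, and let $\chi$ be the character of $f_0$. The group $N_j/N_{j+1}$ is generated by $j$-fold commutators of conjugates of colours occurring in $\Theta$. So there are distinct coordinates outside $\Theta$, which we name $1,\dots,j$, and elements $u_l\in G$, with
$$\chi([g_1^{u_1},\dots,g_j^{u_j}])\ne1.$$

Put $J=\{1,\dots,j\}$ and $I=J\cup\{0\}$. Fix the presentation and the coordinates outside $I$. For $B\subset I$, let $\psi_B$ be $\psi_{\mathbf q}$ with the coordinates in $I\setminus B$ switched off. Then $B\mapsto\psi_B(y)$ is a cube for every $y$.

For $i\in\Theta\setminus\{0\}$, the function $f_i$ factors through $G/N_{j+1}$. By Lemma 4.1(a), its factor has lower order. By Lemma 4.1(b), the factor with $i=0$ is a function of lower order times
$$f(q_0,\dots,q_j)=f_0(\psi_J(y_{q_0})).$$
It therefore suffices to show that $\mathbb E\|f\|^{2^{j+1}}\ll\delta(\mathfrak s)$.

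Let $\psi^\alpha$ be $\psi_J$ formed with the primes $q_1^{\alpha_1},\dots,q_j^{\alpha_j}$. Put $\iota=(\psi^\alpha)_\alpha:F\to G^{2^j}$. The inner product in (4.1) is $\Psi(\iota(y_{q_0}))$, where $\Psi((y_\alpha))=\prod_\alpha\mathcal C^{|\alpha|}f_0(y_\alpha)$.

Assume that the primes defining $\iota$ are distinct. Then $\psi^0$ is surjective, because the colour $g_0$ also occurs outside $\Theta$. Lift each $u_l$ through $\psi^0$ to $\tilde u_l\in F$, and put
$$w=[x_{q_1^0}^{\tilde u_1},\dots,x_{q_j^0}^{\tilde u_j}].$$
Then $\psi^\alpha(w)=1$ for $\alpha\ne0$, while $\chi(\psi^0(w))\ne1$. Translation by $\iota(w)$ multiplies $\Psi$ by this nontrivial scalar, so $\Psi$ has mean zero on $\iota(F)$. Lemma 3.1(b) finishes the proof. ∎

### 4.3. The upper bound in Theorem C

We use the standard estimate [HT, Theorem 01] that, for bounded $f\ge0$,
$$\sum_{|\mathfrak a|\le X,\ \mathfrak a\text{ squarefree}}\ \prod_{q\mid\mathfrak a}f(q)\ll\frac XL\prod_{|q|\le X}\Big(1+\frac{f(q)}{|q|}\Big).\tag{4.3}$$

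For any presentation, $\varphi$ is determined by the values of $\varphi\theta$ on the generators of $F$. So $O(|C|^{\omega(\mathfrak a)})$ of the maps being counted ramify outside $S$ exactly at $\mathfrak a$. Apply (4.3) with $f=2|C|$. For a large constant $B$, it shows that the maps with $\omega(\mathfrak a)>B\log L$ number $O(X)$. We discard them.

For each remaining $\varphi$, let $\mathfrak s$ be the product of its ramified primes outside $S$ of norm at most $z$. Let $\psi_\varnothing$ record the values of $\varphi\theta$ on the $e_i$ and on the $x_q$ with $q\mid\mathfrak s$. Let $k_c$ be the number of larger primes with $\varphi(\tau_q)=c$, and put $k=\sum_ck_c$.

Fix these data, and fix a colouring of $k$ coordinates in which $k_c$ have colour $c$. Then $\varphi\theta=\psi_{\mathbf q}$ for $\prod_ck_c!$ tuples with distinct entries. By (2.2), these tuples satisfy $\psi_{\mathbf q}(y_{q_i})\in C_G(g_i)$ for all $i$.

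The tuples lie in boxes on which $|\mathfrak s|\prod_i|q_i|\le2X$. Let $n_k(\mathfrak s)$ count the squarefree ideals $\mathfrak n$ with $|\mathfrak{sn}|\le2X$ that have $k$ prime factors, all of norm greater than $z$. At least half of the tuples in any box have distinct entries. So these boxes contain at most $2\,k!\,n_k(\mathfrak s)$ tuples in total.

Average over the presentation and apply Proposition 4.2, leaving $\min(k_c,D)$ coordinates of each colour $c$ outside $\Theta$. We have $\sum_{c\in C}[G:C_G(c)]^{-1}=b$. By the multinomial theorem, the number of maps is
$$\ll\sum_{\mathfrak s}|C|^{\omega(\mathfrak s)}\sum_{k\le B\log L}n_k(\mathfrak s)\big(b^k+L^{O(1)}\delta(\mathfrak s)^\vartheta\big).$$
By (4.3), the first term contributes $O(XL^{b-1+|C|\varepsilon})$. The second contributes $O(X)$, by Lemma 3.1(a) and the bound $\sum_kn_k(\mathfrak s)\ll X/|\mathfrak s|$. Since $\varepsilon$ is arbitrary, the upper bound follows. ∎

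## 5. Reciprocity

In this section $\mathfrak s=1$. The group $G$ has class $j\ge1$ and is generated by the colours, which satisfy $g_i^2=1$. Thus $Z=\gamma_j(G)$ is central and elementary abelian. Let $\mathcal W$ be the event that $\psi_{\mathbf q}=\psi_\varnothing$ on $W$.

**Proposition 5.1.** *Suppose that each colour occurs at least $j+2$ times. For every coordinate $i$, let $\chi_i$ be a character of $Z$. Let $f_i:G\to\mathbb C$ satisfy $|f_i|\le1$ and $f_i(\zeta y)=\chi_i(\zeta)f_i(y)$ for $\zeta\in Z$. If two coordinates of the same colour have different characters, then*
$$\mathbb E\Big[1_{\mathcal W}\prod_if_i(\psi_{\mathbf q}(y_{q_i}))\Big]$$
*is negligible.*

No coordinate is omitted here. The proof needs two lemmas.

Name $j+1$ of the coordinates $0,\dots,j$. Put $I=\{0,\dots,j\}$ and $J_i=I\setminus\{i\}$. Let $\mathbb A$ be the free associative $\mathbb F_2$-algebra on $X_0,\dots,X_j$, modulo the monomials with a repeated letter. Let $\mathbb A_B$ be the span of the monomials whose set of indices is $B$. For $B\subset I$, define homomorphisms on $F$ that kill the $e_i$ by
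$$\psi'_B(x_q)=\prod_{l\in B,\ q_l=q}g_l\in G,\qquad m_B(x_q)=\prod_{l\in B,\ q_l=q}(1+X_l)\in\mathbb A^\times.$$

Consider the orderings $(l_1,\dots,l_j)$ of $J_i$ with $l_1=\min J_i$. The corresponding Lie brackets $[X_{l_1},\dots,X_{l_j}]$ are linearly independent, since $X_{l_1}\cdots X_{l_j}$ is the only monomial of the bracket that begins with $X_{l_1}$. So we can choose a linear form $\ell_i$ on $\mathbb A_{J_i}$ with
$$(-1)^{\ell_i([X_{l_1},\dots,X_{l_j}])}=\chi_i([g_{l_1},\dots,g_{l_j}])$$
for these orderings. We make this choice depend only on $\chi_i$ and the colours $(g_l)_{l\in J_i}$. Extend $\ell_i$ by zero on the other $\mathbb A_B$.

**Lemma 5.2.** *The value $f_i(\psi'_{J_i}(y))\,(-1)^{\ell_i(m_{J_i}(y))}$ is determined by the elements $\psi'_B(y)$ and $m_B(y)$ with $B\subsetneq J_i$.*

*Proof.* Write $J=J_i$. All these maps factor through the free pro-2 group on letters $\xi_l$, $l\in J$, via $x_q\mapsto\prod_{q_l=q}\xi_l$. Their images are finite, so we may work in the discrete free group $\Phi$ on the $\xi_l$.

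Suppose that $y,y'\in\Phi$ have the same values for all $B\subsetneq J$, and put $u=y'y^{-1}$. Let $d_l$ be the endomorphism of $\Phi$ that kills $\xi_l$ and fixes the other letters. Replacing $u$ by $u\,d_l(u)^{-1}$ changes none of the $\psi'_B(u)$ or $m_B(u)$ with $B\subset J$. After doing this for each $l$ in turn, $u$ is killed by every $d_l$.

Every nonconstant monomial in the integral Magnus expansion of $u$ now contains every letter. By Magnus's theorem, $u\in\gamma_j(\Phi)$, and its class modulo $\gamma_{j+1}(\Phi)$ is a multilinear element of the free Lie ring. Such elements are spanned by the brackets with first index $\min J$. Hence
$$\psi'_J(u)\in Z,\qquad m_J(u)\in1+\mathbb A_J,\qquad\chi_i(\psi'_J(u))=(-1)^{\ell_i(m_J(u))}.$$
So passing from $y$ to $y'$ multiplies the two factors by the same sign. ∎

Let $\mu_i(q_0,\dots,q_j)$ be the $\mathbb A_{J_i}$-component of $m_{J_i}(y_{q_i})$. The *boundary data* of $(q_0,\dots,q_j)$ are the elements $m_B(y_{q_i})$ with $i\in I$ and $B\subsetneq J_i$, together with the elements $m_B(w)$ with $w\in W$ and $B\subsetneq I$. They are cylinder functions.

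**Lemma 5.3.** *There are linear maps $r_i:\mathbb A_{J_0}\to\mathbb A_{J_i}$, depending only on $j$ and with $r_0$ the identity, that have the following property. Let $q_l^0,q_l^1$, for $l\in I$, be distinct primes of $\mathcal P$. Suppose that all $2^{j+1}$ tuples $q^\alpha=(q_l^{\alpha_l})_l$ have the same boundary data. Then the sums $M_i=\sum_\alpha\mu_i(q^\alpha)$ satisfy $M_i=r_i(M_0)$.*

*Proof.* Let $\iota:F\to\mathbb A^\times$ send both $x_{q_l^0}$ and $x_{q_l^1}$ to $1+X_l$, and kill all other generators. The coefficient of a monomial of length $t\ge1$ in $\iota(y)$ is a sum of $2^t$ Magnus coefficients of $y$. It vanishes if these are all equal.

The hypothesis therefore shows that $\iota(W)$ lies in the central elementary abelian subgroup $\mathcal Z=1+\mathbb A_I$. It also shows that
$$\iota(y_{q_i^a})\equiv1+Y_i^a\pmod{\mathbb AX_i\mathbb A},\qquad Y_i^a\in\mathbb A_{J_i},\qquad Y_i^0+Y_i^1=M_i.$$
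For $q=q_i^a$ the norm $|q|$ is odd, so
$$\iota\big(y_qx_qy_q^{-1}x_q^{-|q|}\big)=1+X_iY_i^a+Y_i^aX_i\in\mathcal Z.\tag{5.1}$$
By Lemma 2.1, $\iota$ induces a homomorphism $G_K\to\mathbb A^\times/\mathcal Z$. It is split at $S$ and unramified outside the $q_i^a$.

Push the obstruction to lifting it to $\mathbb A^\times$ forward along a character of $\mathcal Z$. This gives a class in $H^2(K,\mathbb F_2)=\mathrm{Br}(K)[2]$, whose local invariants vanish away from the $q_i^a$. The element (5.1) does not change if $\iota(x_q)$ and $\iota(y_q)$ are multiplied by elements of $\mathcal Z$. So the invariant at $q_i^a$ vanishes exactly when the character kills (5.1).

The invariants sum to zero for every character of $\mathcal Z$. Hence
$$\sum_{i\in I}(X_iM_i+M_iX_i)=0.$$
Take the coefficient of a monomial $X_aPX_{a'}\in\mathbb A_I$. It shows that the coefficient of $PX_{a'}$ in $M_a$ equals the coefficient of $X_aP$ in $M_{a'}$. Thus the coefficients of $\sum_iX_iM_i$ are invariant under cyclic rotation of monomials. Rotating $X_0$ to the front defines the maps $r_i$. ∎

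*Proof of Proposition 5.1.* Each $f_i$ is the average of two functions of modulus 1 with the same character. So we may assume $|f_i|=1$.

Take two coordinates with the same colour and different characters. These characters differ on some $j$-fold commutator $[g_1,\dots,g_j]$ of colours. Choose $j$ further coordinates with these colours, and name them $1,\dots,j$.

Either of the first two coordinates may be named 0. The forms $\ell_1,\dots,\ell_j$ are the same for both choices, while the two forms $\ell_0$ differ on $[X_1,\dots,X_j]$. Make the choice for which
$$\ell=\sum_{i\in I}\ell_i\circ r_i\qquad\text{satisfies}\qquad\ell([X_1,\dots,X_j])=1.$$

Fix the presentation and the coordinates outside $I$, and use cubes with $N=G$. By Lemma 4.1(a), the factor $1_{\mathcal W}$ and the factors with $i\notin I$ have lower order.

For $i\in I$, apply Lemma 4.1(b) on $J_i\sqcup\{*\}$, where $*$ switches on $\psi_\varnothing$ and all coordinates outside $J_i$. Up to a function of lower order, this replaces the $i$-th factor by $f_i(\psi'_{J_i}(y_{q_i}))$. By Lemma 5.2, the whole integrand is a function of lower order times
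$$f=(-1)^{\sum_{i\in I}\ell_i(\mu_i)}.$$

Partition the range of $(q_0,\dots,q_j)$ into $L^{O(1)}$ sets $\Omega$, each an intersection of level sets of cylinder functions. Do this so that both the lower-order factor and the boundary data are constant on each $\Omega$. Put $f'=(-1)^{\ell(\mu_0)}$. By (4.2) and Lemma 5.3,
$$|\mathbb E_{q_0,\dots,q_j}f1_\Omega|^{2^{j+1}}\le\|f1_\Omega\|^{2^{j+1}}=\|f'1_\Omega\|^{2^{j+1}}+\text{negligible}\le\|f'\|+\text{negligible}.$$
The error accounts for coinciding primes. For the last inequality, fix all the $q_l^1$ in the definition of the norm and apply (4.2) in the variables $q_l^0$.

It remains to bound $\mathbb E\|f'\|$. Let $\iota$ send $x_{q_l^0}$ and $x_{q_l^1}$ to $1+X_l$ for $1\le l\le j$, and kill the other generators. When these primes are distinct, the inner product in (4.1) for $f'$ is $(-1)^{\ell(\iota(y_{q_0}))}$, where $\ell$ is applied to the $\mathbb A_{J_0}$-component.

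Multiplication by $1+[X_1,\dots,X_j]\in\iota(F)$ changes the sign of $(-1)^\ell$. So this function has mean zero on $\iota(F)$, and Lemma 3.1 shows that $\mathbb E\|f'\|$ is negligible. ∎

## 6. The lower bound

### 6.1. The inductive statement

Fix $\chi_0$ as in Theorem C. Let $D$ be 2 plus the class of the group in that theorem.

A *system* consists of:

* a finite 2-group $G$ of class at most $D-2$;
* a finite set $\Lambda$ of *labels*, with a marked label $\lambda_0$;
* generators $g_\lambda$ of $G$ with $g_\lambda^2=1$, and subgroups $H_\lambda\ni g_\lambda$, for $\lambda\in\Lambda$.

Put $\psi_\varnothing=g_{\lambda_0}^{\chi_0\theta}$. This map kills every $x_q$ and does not depend on the presentation.

A coordinate $i$ with label $\lambda(i)$ receives the colour $g_{\lambda(i)}$. A labelled tuple is *successful* if $\mathcal W$ holds and $\psi_{\mathbf q}(y_{q_i})\in H_{\lambda(i)}$ for every $i$. We compare the probability of success with
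$$\rho=\prod_i[G:H_{\lambda(i)}]^{-1}.$$
Since $\rho\ge L^{-O(1)}$, negligible errors are harmless.

For $0<t\le1$, let $\mathcal V(k,t)$ be the union of the boxes with $k$ cells whose upper endpoints have product in $(X^t/4,X^t]$. Put $\kappa=1-2\varepsilon$. For $t\gg1$ and $1\le k=O(\log L)$,
$$|\mathcal V(k,t)|\gg X^tL^{-1}(\kappa\log L)^{k-1}.\tag{6.1}$$
To see this, choose $k-1$ primes with norms in $(z,\exp(L^{1-\varepsilon})]$, and let $Y=X^{o(1)}$ be the product of their norms. Then choose a last prime with norm in $(X^t/(4Y),X^t/(2Y)]$. The prime ideal theorem and Mertens's estimate give (6.1).

A *layout* is a pair of integers $n\ge1$ and $n'\ge0$. Given integers $k_\lambda$ with $D\le k_\lambda=O(\log L)$, it specifies $n$ *blocks* of $k_\lambda$ coordinates with label $\lambda$, for each $\lambda$. It also specifies $n'$ blocks of $D$ coordinates with label $\lambda_0$.

Write $k_\beta$ for the length of a block $\beta$. For a vector of *sizes* $\mathbf t=(t_\beta)$, let $\mathbb P_{\mathbf t}$ refer to a uniform tuple in $\prod_\beta\mathcal V(k_\beta,t_\beta)$ and a random presentation. This set is a disjoint union of boxes, so Propositions 4.2 and 5.1 apply to $\mathbb P_{\mathbf t}$.

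For $\mathbf u\in\mathbb R^\Lambda$, let $\mathcal A(\mathbf u)$ be the affine space of size vectors in which the sizes with label $\lambda$ sum to $u_\lambda$, for each $\lambda$. We give it Lebesgue measure, a zero-dimensional space having measure 1.

**Proposition 6.1.** *Every system has a layout with the following property. For each $\eta>0$ there is $\eta'>0$ such that, for all large $X$, all $(k_\lambda)$ as above and all $\mathbf u\in[\eta,1]^\Lambda$, the set*
$$\{\mathbf t\in\mathcal A(\mathbf u):\ \text{all }t_\beta\ge\eta',\quad\mathbb P_{\mathbf t}(\text{success})\ge\eta'\rho\}$$
*has measure at least $\eta'$.*

*Proof.* We induct on the class $j$ of $G$. For trivial $G$, take $(n,n')=(1,0)$.

Let $j\ge1$. Put $Z=\gamma_j(G)$, write bars for images in $\bar G=G/Z$, and put $\bar\rho=\prod_i[\bar G:\bar H_{\lambda(i)}]^{-1}$.

**Step 1: reduction to boundedly many conditions in $Z$.** Let $Z_\lambda=H_\lambda Z/H_\lambda$, an $\mathbb F_2$-vector space, and let $d_\lambda:H_\lambda Z\to Z_\lambda$ be the quotient map. Call a tuple *nearly successful* if $\mathcal W$ holds, $\psi_{\mathbf q}(y_{q_i})\in H_{\lambda(i)}Z$ for all $i$, and
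$$\sum_{i:\,\lambda(i)=\lambda}d_\lambda(\psi_{\mathbf q}(y_{q_i}))=0\qquad\text{for every }\lambda.\tag{6.2}$$

The function $1_{H_\lambda}$ is the average of the functions $\chi\circ d_\lambda$, extended by zero to $G$, as $\chi$ runs over the characters of $Z_\lambda$. Expand the probability of success in this way. By Proposition 5.1, a term is negligible unless its characters depend only on the labels. Summing the remaining terms gives
$$\mathbb P_{\mathbf t}(\text{success})=\frac{\rho}{\bar\rho}\Big(\prod_\lambda|Z_\lambda|\Big)\mathbb P_{\mathbf t}(\text{near success})+\text{negligible}.$$
So it suffices to obtain $\mathbb P_{\mathbf t}(\text{near success})\gg\bar\rho$.

**Step 2: a larger system of smaller class.** Fix an integer
$$s>(|W|+|\Lambda||G|)(2|G|+2).$$
It does not depend on $X$. Let $V$ be the space of polynomial functions $v:\mathbb F_2^s\to\mathbb F_2$ of degree at most 2 with $v(0)=0$. Let $v_*$ be the constant function 0 if $g_{\lambda_0}\in Z$, and the constant function 1 otherwise.

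The new labels are the pairs $(\lambda,v)\in\Lambda\times V$, together with the marked label $(\lambda_0,v_*)$. Define
$$\hat g_{\lambda,v}=\big(\bar g_\lambda^{\,v(\omega)}\big)_{\omega\in\mathbb F_2^s},\qquad\hat G=\langle\hat g_{\lambda,v}\rangle\subset\bar G^{\,\mathbb F_2^s},$$
$$\hat H_{\lambda,v}=\{y\in\hat G:\ y_\omega\in\bar H_\lambda\text{ whenever }v(\omega)=1\}.$$
This system has class less than $j$, so it has a layout by induction. Use the lengths $k_{\lambda,v}=k_\lambda$ for $v\in V$, and the length $D$ for the label $(\lambda_0,1)$ if it occurs. Let $\mathcal S$ be the event of success for the new system, and let $\hat\rho$ be its value of $\rho$.

Given a tuple for the new system and $\omega\in\mathbb F_2^s$, keep the blocks whose label $(\lambda,v)$ has $v(\omega)=1$, and relabel them by $\lambda$. This gives a tuple $\mathbf q^\omega$ for the original system. Write $\psi_\omega=\psi_{\mathbf q^\omega}$. Modulo $Z$, this is the $\omega$-component of the homomorphism to $\hat G$.

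For $\omega\ne0$, exactly half of the $v\in V$ have $v(\omega)=1$. Hence all $\mathbf q^\omega$ with $\omega\ne0$ have the same layout. We take this as the layout of the original system.

**Step 3: on $\mathcal S$, some $\mathbf q^\omega$ with $\omega\ne0$ is nearly successful.** On $\mathcal S$, the conditions $\psi_\omega(y_{q_i})\in H_{\lambda(i)}Z$ hold for all coordinates of every $\mathbf q^\omega$. It remains to arrange $\mathcal W$ and (6.2).

Both hold at $\omega=0$. If $v_*=0$, then $\mathbf q^0$ is empty. If $v_*=1$, then all its coordinates have label $\lambda_0$, and $\psi_0$ takes values in $\langle g_{\lambda_0}\rangle\subset H_{\lambda_0}$. This gives (6.2). In this case $\mathcal W$ holds modulo $Z$ on $\mathcal S$, and therefore holds exactly, because $\langle g_{\lambda_0}\rangle\cap Z=1$.

Let $\mathfrak m$ be the augmentation ideal of $\mathbb F_2[G]$. The functions $\omega\mapsto P(\omega)a$, with $a\in\mathfrak m^r$ and $\deg P\le2r$ for some $r\ge0$, span a finite ring. Since $g^{v(\omega)}=1+v(\omega)(g-1)$, this ring contains $\omega\mapsto\psi_\omega(y)$ for each generator $y$ of $F$. It therefore contains this function for every $y\in F$.

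Every function $G\to\mathbb F_2$ extends to a linear form on $\mathbb F_2[G]$, and $\mathfrak m^{|G|}=0$. So every $\mathbb F_2$-valued function of $\psi_\omega(y)$ is a polynomial in $\omega$ of degree at most $2|G|$.

Thus $\mathcal W$ is given by $|W|$ equations of degree at most $2|G|$. Extend $d_\lambda$ arbitrarily to $G$. Then (6.2) for $\mathbf q^\omega$ reads
$$\sum_iv_i(\omega)\,d_\lambda(\psi_\omega(y_{q_i}))=0,$$
where $i$ runs over all coordinates with a label of the form $(\lambda,v_i)$. These are at most $|\Lambda||G|$ equations of degree at most $2|G|+2$.

The sum of all the degrees is less than $s$, and $\omega=0$ is a solution. By the Chevalley–Warning theorem there is another solution.

**Step 4: a second moment.** We claim that for each $\omega\ne0$,
$$\mathbb E\big[\mathbb P(\mathcal S\mid\mathbf q^\omega,\text{ presentation})^2\big]\ll\hat\rho^{\,2}/\bar\rho.\tag{6.3}$$
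The left side is the probability that two tuples both succeed, when they share $\mathbf q^\omega$ and their other coordinates are independent.

Regard the pair as one tuple coloured in $\hat G\times\hat G$. Shared coordinates have colours $(\hat g,\hat g)$, and the others have colours $(\hat g,1)$ or $(1,\hat g)$. Let $M$ be the normal closure in $\hat G$ of the $\hat g_{\lambda,v}$ with $v(\omega)=0$. The colours generate
$$\tilde G=\{(y,y')\in\hat G\times\hat G:\ y\equiv y'\bmod M\}.$$

Drop the conditions at $W$. Also drop the conditions at $D$ coordinates of each label in each copy, and at all coordinates with label $(\lambda_0,1)$. Only boundedly many coordinates are dropped. Now apply Proposition 4.2 to $\tilde G$.

Writing $\hat H$ for the subgroup attached to a coordinate, an unshared coordinate contributes the density $[\hat G:\hat H]^{-1}$. A shared coordinate contributes
$$\frac{|\hat H|\,|\hat H\cap M|}{|\hat G|\,|M|}=[\hat G:\hat H]^{-2}\,[\hat G:\hat HM].$$
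So (6.3) will follow from
$$[\hat G:\hat H_{\lambda,v_0}M]\le[\bar G:\bar H_\lambda]\qquad\text{for }v_0\in V\text{ with }v_0(\omega)=1.\tag{6.4}$$

Let $\Delta$ be the subgroup of those $y\in\hat G$ whose components are all equal on the set $\{v_0=1\}$. Taking this common value gives a homomorphism $\Delta\to\bar G$. Hence $[\Delta:\Delta\cap\hat H_{\lambda,v_0}]\le[\bar G:\bar H_\lambda]$.

If $v\in V$ and $v(\omega)=1$, then $(v+v_0)(\omega)=0$. So for every $\lambda'$,
$$\hat g_{\lambda',v}=\hat g_{\lambda',v_0}\,\hat g_{\lambda',v+v_0}\in\Delta M.$$
The generators with $v(\omega)=0$ lie in $M$, and $\hat g_{\lambda_0,v_*}$ lies in $\Delta$. Thus $\hat G=\Delta M$, which proves (6.4) and (6.3).

Now suppose that a size vector for the new system has $\mathbb P(\mathcal S)\gg\hat\rho$. By Step 3, there is $\omega\ne0$ such that, with probability $\gg\hat\rho$, the event $\mathcal S$ holds and $\mathbf q^\omega$ is nearly successful. Cauchy–Schwarz and (6.3) give
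$$\mathbb P(\mathbf q^\omega\text{ is nearly successful})\gg\bar\rho.\tag{6.5}$$

**Step 5: the sizes.** Let $\hat{\mathcal A}$ be the affine space of size vectors for the new system whose restriction to $\mathbf q^\omega$ lies in $\mathcal A(\mathbf u)$ for every $\omega\ne0$. In terms of the label sums $u_{\lambda,v}$, its equations are
$$\sum_{v:\,v(\omega)=1}u_{\lambda,v}=u_\lambda\qquad(\lambda\in\Lambda,\ \omega\ne0).\tag{6.6}$$
They have a solution that is independent of $v$, with entries between a positive constant and $1/2$.

We claim that each restriction map $\hat{\mathcal A}\to\mathcal A(\mathbf u)$ is surjective. Fix $\lambda$ and $\omega\neq0$. By linear duality, it suffices to prove the following: if a real combination $\sum_{\omega'\ne0}c_{\omega'}v(\omega')$ vanishes for all $v\in V$ with $v(\omega)=0$, then $c_{\omega'}=0$ for $\omega'\ne\omega$. Here values in $\mathbb F_2$ are read as $0,1\in\mathbb R$.

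Given $\omega_1\notin\{0,\omega\}$, choose a linear function $\ell$ with $\ell(\omega)=0$ and $\ell(\omega_1)=1$. Take $v=\ell\ell'$ with $\ell'$ affine. The $\{0,1\}$-valued affine functions span all real functions on $\mathbb F_2^s$. So $c_{\omega'}\ell(\omega')=0$ for all $\omega'$, and $c_{\omega_1}=0$. This proves the claim.

Apply the induction hypothesis to every solution of (6.6) in a small neighbourhood, of fixed radius, of the solution above. By Fubini's theorem, we obtain a bounded subset of $\hat{\mathcal A}$ of measure $\gg1$ on which all sizes are $\gg1$ and $\mathbb P(\mathcal S)\gg\hat\rho$.

A single $\omega$ satisfies (6.5) on a part of this set of measure $\gg1$. The corresponding restriction map is surjective, and its linear part depends only on the system and $\omega$. So the image of this part in $\mathcal A(\mathbf u)$ has measure $\gg1$. Step 1 completes the induction. ∎

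### 6.2. The lower bound in Theorem C

Use the system with $\Lambda=C$, $\lambda_0=c_0$, $g_c=c$ and $H_c=C_G(c)$. Let $T$ be the number of blocks in its layout. Let $K_c=nk_c+O(1)$ be the number of coordinates with label $c$.

Let $\mathbf u$ vary subject to $\sum_cu_c=1$ and $u_c\ge1/(2|C|)$. Proposition 6.1 gives a set of measure $\gg1$ in the hyperplane $\sum_\beta t_\beta=1$ on which all $t_\beta\gg1$ and $\mathbb P_{\mathbf t}(\text{success})\gg\rho$. For each such $\mathbf t$, (6.1) shows that the expected number of successful tuples with distinct entries in $\prod_\beta\mathcal V(k_\beta,t_\beta)$ is
$$\gg\rho\,XL^{-T}(\kappa\log L)^{\sum_cK_c-T}.$$

A given tuple occurs only for $\mathbf t$ in a set of measure $O(L^{1-T})$. Integrate over $\mathbf t$. We find that for some presentation there are
$$\gg\frac XL\,\rho\,(\kappa\log L)^{\sum_cK_c-T}\tag{6.7}$$
successful tuples with distinct entries and $\prod_i|q_i|\le X$.

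By Lemma 2.1, each of them gives a surjection $\varphi$ of the required kind. It equals $c_0^{\chi_0}$ on the chosen decomposition groups at $S$, and outside $S$ it ramifies exactly at the $q_i$. Each $\varphi$ arises from at most $\prod_cK_c!$ tuples.

Put $a_c=\kappa/[G:C_G(c)]$, so that $\sum_ca_c=\kappa b$. Take $k_c=\lfloor a_c(\log L)/n\rfloor$. By Stirling's formula, the number of surjections is
$$\gg\frac{X}{L(\log L)^T}\prod_{c\in C}\frac{(a_c\log L)^{K_c}}{K_c!}\gg\frac{XL^{(1-2\varepsilon)b-1}}{(\log L)^{O(1)}}.$$
Since $\varepsilon$ is arbitrary, this proves Theorem C. ∎

## 7. Quadratic fields

*Proof of Theorem A.* The sum counts $r$-tuples $(\varphi_1,\dots,\varphi_r)$ of surjections belonging to the same discriminant $d$. On any inertia group, each $\varphi_i$ has the same kernel as the quadratic character of $\mathbb Q(\sqrt d)$. So the nontrivial inertia groups of $\varphi=(\varphi_1,\dots,\varphi_r)$ are generated by elements of $C^r$, and the ramified primes are those dividing $d$.

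The image $H$ of $\varphi$ projects onto every factor. By Minkowski's theorem it is generated by $H\cap C^r$. Theorem C with $K=\mathbb Q$ and $S=\{2,\infty\}$, summed over the possible $H$, gives the upper bound.

For the lower bound, take $H$ attaining $b_r$ and any $c_0\in H\cap C^r$. Let $\chi_0$ be trivial for $d>0$, and let it be the character of $\mathbb Q(i)$ for $d<0$. Theorem C supplies $X(\log X)^{b_r-1+o(1)}$ surjections onto $H$, equal to $c_0^{\chi_0}$ at 2 and $\infty$, whose odd ramified primes have product at most $X/4$.

Since $H\cap C^r$ generates $H$, the $r$ components of such a map define the same quadratic field. Every nontrivial inertia group, including those at 2 and $\infty$, is generated by an element of $C^r$. So each component is unramified over this field. The discriminant has the required sign and satisfies $|d|\le X$. In the imaginary case, complex conjugation maps to $c_0$. ∎

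*Proof of Corollary B.* (1) The case $G=1$ is trivial. Otherwise $G'$ is a 2-group of order at least 4 generated by involutions, so it is not cyclic. Its Frattini quotient then has rank at least 2. Hence no single conjugacy class generates $G'$, and $b\ge2$.

Wood's rigidified extensions of type $G'$ [W, §2.1] correspond bijectively to the maps counted by $\nu(d)$, with complex conjugation mapping to $(1,\sigma)$ when $d<0$. The surjection onto $G$ is the first component of $\varphi$ restricted to $G_{\mathbb Q(\sqrt d)}$, and her involution $y$ is the element mapping to $(1,\sigma)$. Each extension has a bounded, nonzero number of rigidifications.

There are $\asymp X$ quadratic fields of each sign with $|d|\le X$. By Theorem A the average is $(\log X)^{b-1+o(1)}$, which tends to infinity.

(2) The involutions $((g,g^{-1}),\sigma)$, for $g\in G$, generate an admissible subgroup of $G\wr S_2$. Apply (6.7) to this group with all $k_c=D$, with $\chi_0$ as above, and with $X/4$ in place of $X$. We obtain $\gg X/\log X$ successful tuples of bounded length. Each gives an unramified $G$-extension of a quadratic field with $0<\pm d\le X$. Each $d$ arises from boundedly many tuples.

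(3) Let $G'$ be the quotient of $C_2*C_2*C_2=\langle x_1,x_2,x_3\rangle$ by $\gamma_3$, with $\pi(x_i)=\sigma$. It has order 64, and $Z=[G',G']\cong\mathbb F_2^3$ is central.

The square of $x_1x_2x_3$ is the product of the three basic commutators, which is nontrivial. So $C=x_1Z\cup x_2Z\cup x_3Z$. Each conjugacy class in $C$ has 4 elements, so $b=6$.

Now take $H=\{(g,g\zeta):g\in G',\ \zeta\in Z\}\cong G'\times Z$. The set $H\cap C^2$ corresponds to $C\times Z$. It generates $H$ and consists of 48 conjugacy classes. Hence $b_2\ge48>36=b^2$. Klys's counting function is a constant multiple of $\nu(d)$, so Theorem A contradicts his predicted second moment. ∎

## References

[A1] B. Alberts, *Statistics of the first Galois cohomology group: a refinement of Malle's conjecture*, Algebra Number Theory 15 (2021).

[A2] B. Alberts, *Cohen–Lenstra moments for some nonabelian groups*, arXiv:1606.07867.

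[AK] B. Alberts and J. Klys, *The distribution of $H_8$-extensions of quadratic fields*, arXiv:1611.05595.

[D] J. L. Demeio, *Solvable descent and the Grunwald problem for solvable groups*, arXiv:2604.18099.

[FK] É. Fouvry and J. Klüners, *On the 4-rank of class groups of quadratic number fields*, Invent. Math. 167 (2007).

[G] W. T. Gowers, *Hypergraph regularity and the multidimensional Szemerédi theorem*, Ann. of Math. 166 (2007).

[HK] B. Host and B. Kra, *Nonconventional ergodic averages and nilmanifolds*, Ann. of Math. 161 (2005).

[HT] R. R. Hall and G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.

[Kl] J. Klys, *Moments of unramified 2-group extensions of quadratic fields*, arXiv:1710.00793.

[KNS] J. König, D. Neftin and J. Sonn, *Unramified extensions over low degree number fields*, arXiv:1901.03985.

[Ko] H. Koch, *Galois Theory of $p$-Extensions*, Springer, 2002.

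[Kö] J. König, *On unramified solvable extensions of small number fields*, arXiv:2010.14790.

[KP] P. Koymans and C. Pagano, *On Malle's conjecture for nilpotent groups*, Trans. Amer. Math. Soc. Ser. B 10 (2023).

[LO] J. C. Lagarias and A. M. Odlyzko, *Effective versions of the Chebotarev density theorem*, in *Algebraic Number Fields*, Academic Press, 1977.

[LS] R. J. Lemke Oliver and A. Smith, *Faithful Artin induction and the Chebotarev density theorem*, arXiv:2405.08383.

[Mo] M. Morishita, *Knots and Primes*, Springer, 2012.

[NSW] J. Neukirch, A. Schmidt and K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[Sm] A. Smith, *$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture*, arXiv:1702.02325.

[St] H. M. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).

[W] M. M. Wood, *Nonabelian Cohen–Lenstra moments*, Duke Math. J. 168 (2019); arXiv:1702.04644.
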